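\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Cy{\mathcal{C}}
\newcommand\Nb{\mathcal{N}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Failure of Unique Continuation for Piecewise Constant
Conductivities with Interfaces of Finite Area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that unique continuation fails for the conductivity equation with
coefficients of bounded variation in every dimension $n\ge3$. The conductivity
in our example is scalar and takes three values, and the phases have finite,
in fact arbitrarily small, perimeter. A nonzero solution vanishes on a half
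space. The construction doubles the frequency of a harmonic function by means
of a sparse array of twisted wires. A realization theorem then turns smooth
pairs of potential and current into exact solutions for three-phase media,
with a bound on the interface area. Runge approximation and approximate
controllability of a heat equation fail for the same medium.
\end{abstract}

\section{Introduction}

This paper is concerned with \emph{unique continuation} for the conductivity
equation
\begin{equation}\label{eq:cond}
\dv(\gamma\nabla u)=0 .
\end{equation}
Here $\gamma$ is a scalar function on a domain in $\R^n$, bounded from above
and below by positive constants. A solution which vanishes on an open set is
known to vanish identically if
\begin{remunerate}
\item $n=2$ (see \cite{Ale} and the references there),
\item $\gamma$ is Lipschitz \cite{AKS}, belongs to $W^{1,p}$ with $p>n$
      \cite{Wol}, or is H\"older continuous with exponent $1/2$ \cite{Liu},
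\item $\gamma$ is regular on both sides of a smooth interface, across which
      it may jump \cite{LL,DFLVW}.
\end{remunerate}
Our subject is the class of conductivities of \emph{bounded variation}, and
within this class the piecewise constant functions
\begin{equation}\label{eq:three}
\gamma=1+(\kappa-1)\chi_{D_+}+(\kappa^{-1}-1)\chi_{D_-},\qquad
\Per(D_+)+\Per(D_-)<\infty ,
\end{equation}
where $D_+$ and $D_-$ are disjoint and $\Per$ is the perimeter in the sense of
De~Giorgi. Such media are the natural unknowns in optimal design and in
inverse problems with a perimeter penalty. Bounded variation is also a
standard hypothesis in the control of the heat equation, where positive
results cover one dimension \cite{FZ}, stratified media \cite{BDL} and smooth
interfaces \cite{DOP}. To our knowledge, it has been open whether bounded
variation implies unique continuation when $n\ge3$.

We answer this question in the negative. Theorem~\ref{th:main} provides a
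conductivity \eqref{eq:three} on $\R\times(\R/2\pi\Z)^2$, with arbitrarily
small perimeter, and a solution of \eqref{eq:cond} which is a nonzero harmonic
function on one side of a thin layer and is zero on the other side.

\bigskip\noindent
The classical counterexamples are due to Pli\'s \cite{Pli}, Miller
\cite{Mil}, Mandache \cite{Man} and Filonov \cite{Fil}; see Jeznach
\cite{Jez} for a nearly matching positive result. Their coefficients are
matrix valued and are varied on whole cross sections, so that the total
variation is infinite. Matrix coefficients can be approximated by scalar
composites (Marino \& Spagnolo \cite{MS}), but this neither preserves the
vanishing of a solution nor bounds the interface area. Scalar counterexamples
to a different property, uniqueness in Calder\'on's problem, have recently
been found in $L^\infty$ \cite{OAI} and below $W^{1,2}$ \cite{Sharp}.

From Pli\'s and Miller we take the scheme of raising the frequency in
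infinitely many layers of finite total thickness. That thin conducting fibers
transport a potential over long distances is familiar from homogenization
\cite{CS}. We also use simple laminates, polarization tensors \cite{AK}, and
an iteration on rapidly decreasing scales in the spirit of Nash \cite{Nas}.

\bigskip\noindent
The paper is organized as follows. In Section~\ref{sec:real} we introduce
admissible pairs and show that they can be realized by three-phase media. In
Section~\ref{sec:pair} we construct an admissible pair which doubles the
frequency. The counterexample is assembled in Section~\ref{sec:iter}, and
Section~\ref{sec:cons} contains two consequences.

\section{Analysis of Three-Phase Conductivities}\label{sec:real}

The following conventions are used throughout.
\begin{remunerate}
\item $S$ is a positive integer and $\Cy_S=\R\times(\R/2\pi S\Z)^2$, with
      points $X=(t,x)$. The open $\varrho$-neighborhood of a set $A$ is
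      $N(A,\varrho)$. Constants never depend on $S$.
\item $\Gamma=1/(4\pi|X|)$. The mollifier $\eta$ is the multiple of
      $\exp(-1/(1-|X|^2))$ on the unit ball with integral one. It satisfies
      $|\partial^\alpha\eta|\le C^{|\alpha|+1}(|\alpha|!)^2$. We set
      $\eta_\sigma=\sigma^{-3}\eta(\cdot/\sigma)$ and
      $K_\sigma=\Gamma-\Gamma*\eta_\sigma$. Then
      $-\Delta K_\sigma$ is the Dirac mass minus $\eta_\sigma$, and by
      Newton's theorem $K_\sigma=0$ for $|X|\ge\sigma$.
\item A \emph{weight} is a positive function whose logarithm has Lipschitz
      constant at most $5$.
\item A \emph{three-phase conductivity} of contrast $\kappa>1$ equals $1$
      outside countably many disjoint open polyhedra and ellipsoids, and
      equals $\kappa$ or $\kappa^{-1}$ on each of them. The sum of their
      surface areas is denoted by $\area(\gamma)$. Thus
      $\Per(D_+)+\Per(D_-)\le\area(\gamma)$.
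\end{remunerate}

\subsection{Towards a Counterexample}
We first describe informally the two difficulties.
\begin{remunerate}
\item We want to pass from $e^{-t}\sin x_1$ to $e^{-2t}\sin2x_1$ with little
      interface. A composite which fills a cross section is too expensive.
      We use one twisted pair of wires in a large period cell. Its potential
      decays at first more slowly than $e^{-t}$, and later faster than
      $e^{-2t}$. In between it dominates both plane waves, and an
      exponentially small change in one wire exchanges them. The twist
      prevents the wires from exciting slowly decaying modes.
\item The equation has to hold exactly. We remove the error of a finite
      laminate by successive generations of small inclusions. The error
      decreases much faster than the distance between the inclusions, and
      therefore their total area is finite.
\end{remunerate}

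\subsection{Relaxed Solution Concept}

\begin{definition}\label{def:adm}
Let $u$ be a smooth function and $J$ a smooth vector field on $\Cy_S$ with
$\dv J=0$. The pair $(u,J)$ is \emph{admissible}, with weights $g$ and
$\theta\le1$ and constants $\mathbf c=(c_0,c_1,\dots)$, $c_j\ge1$, if
\begin{romannum}
\item the \emph{defect} $F=J-\nabla u$ has compact support, and
\item on $\Nb=N(\spt F,1/c_0)$ we have, for all $j\ge0$,
\[
J\cdot\nabla u\ge g^2/c_0,\qquad |\nabla^{j+1}u|\le c_jg,\qquad
|\nabla^jF|\le c_j\theta g .
\]
\end{romannum}
\end{definition}

By the \emph{grid} we mean the union of the planes on which one coordinate
belongs to $2\pi\Z$. The first lemma decouples the cubes of the grid.

\begin{lemma}\label{le:grid}
An admissible pair can be modified inside $\Nb$ so that the defect vanishes to
infinite order on the grid. The new pair is admissible with the same weights,
its constants depend only on $\mathbf c$, and its neighborhood $\Nb$ is
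contained in the old one.
\end{lemma}
\begin{proof}
Consider one plane $\{s=0\}$, with tangential variables $y$, and write
$F=(F_s,F_y)$. The system
\[
\partial_sw=F_s-\dv_y\Psi,\qquad \partial_s\Psi=\nabla_yw-F_y,\qquad
w=0,\ \Psi=0\ \text{ at }s=0,
\]
has a formal solution in powers of $s$. Its coefficients are linear
differential expressions in $F$, evaluated at $s=0$. We sum the series as in
Borel's lemma, cutting off the $j$th term at a distance which depends only on
$j$ and $\mathbf c$. This gives smooth $w,\Psi$ which solve the system to
infinite order at $s=0$, and whose $j$th derivatives are bounded by
$C_j\theta g$.

Given $\epsilon>0$, take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$,
$\chi=1$ near $0$ and $|s\chi'(s)|\le\epsilon$. With $\chi_b=\chi(s/b)$ put
\[
u'=u+\chi_bw,\qquad
J'=J+\bigl(-\dv_y(\chi_b\Psi),\,\partial_s(\chi_b\Psi)\bigr).
\]
Then $\dv J'=0$, the new defect vanishes to infinite order at $s=0$, and the
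modification is supported within distance $b$ of $\spt F$. Let $E=\nabla u$
and $\lambda=\partial_s(s\chi_b)\in[-\epsilon,1+\epsilon]$. Up to errors
$O(bg)$ we have $\nabla u'=(E_s+\lambda F_s,E_y)$ and
$J'=(J_s,J_y-\lambda F_y)$. Hence
\[
J'\cdot\nabla u'=(1-\lambda)\,J\cdot E+\lambda\,(J_s^2+|E_y|^2)+O(bg^2).
\]
Since $(J\cdot E)^2\le(J_s^2+|E_y|^2)(|E|^2+|J|^2)$, this is at least $cg^2$
on $\Nb$ if first $\epsilon$ and then $b$ are small.

We do this for all planes of one direction, and then for the other two
directions. If $F$ vanishes to infinite order on a transversal plane, then so
do $w$ and $\Psi$. Thus the later steps preserve the earlier ones.
\end{proof}

The next two lemmas supply the building blocks for large and for small
defects.

\begin{lemma}\label{le:lam}
Let $L\ge1$, $\kappa>4L^3$, and let $E,J\in\R^3$ satisfy $|E|,|J|\le L$ and
$E\cdot J\ge1/L$. There are a unit vector $n$ and $1$-periodic functions
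$\gamma,w,\Psi$ of $n\cdot X$ such that
\[
\gamma\,(E+\nabla w)=J+\curl\Psi .
\]
Here $\gamma=\kappa$ on a subinterval of the period, $\gamma=\kappa^{-1}$ on
the rest, and the $W^{1,\infty}$ norms of $w,\Psi$ are bounded in terms of $L$
and $\kappa$.
\end{lemma}
\begin{proof}
Let $a$ and $h$ be the arithmetic and the harmonic mean of $\gamma$. The
product $(J-aE)\cdot(J-hE)$ is nonnegative if the subinterval is empty. If it
has length $1/2$, then $ah=1$ and $a>2L^3$, so the product is negative. We
choose the length for which it vanishes. Then there is $n$ such that $J-aE$ is
parallel and $J-hE$ is orthogonal to $n$.

Let $E^\perp=E-(E\cdot n)n$. The field $E^\perp+\gamma^{-1}(J\cdot n)n$ differs
from $E$ by a multiple of $n$ with mean zero, which is a periodic gradient.
Its product with $\gamma$ is $J+(\gamma-a)E^\perp$. The last term is the curl
of $\Phi(n\cdot X)\,E^\perp\times n$, where $\Phi'=\gamma-a$.
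\end{proof}

If $\gamma-1$ has compact support in $\R^3$ and $H$ is harmonic near this
support, the \emph{scattered field} $v\in\dot H^1(\R^3)$ solves
$\dv(\gamma\nabla v)=-\dv((\gamma-1)\nabla H)$. It satisfies
\begin{equation}\label{eq:scat}
v=\dv\Gamma*\bigl((\gamma-1)\nabla(H+v)\bigr),\qquad
\|\nabla v\|_{L^2}\le C\|(\gamma-1)\nabla H\|_{L^2}.
\end{equation}
The symmetric \emph{polarization tensor} $M$ is defined by
$Me=\int(\gamma-1)\nabla(H+v)$ for $H=e\cdot X$.

\begin{lemma}\label{le:dip}
For all nonzero $e,p\in\R^3$ there is a three-phase conductivity with $Me=p$
which equals $1$ outside a ball $B(0,r)$, where $r^3\le C|p|/|e|$ and
$\area(\gamma)\le Cr^2$. The constant depends only on $\kappa$.
\end{lemma}
\begin{proof}
A nonspherical spheroid of conductivity $\kappa$ has a positive definite
polarization tensor with two distinct eigenvalues. A ball of conductivity
$\kappa^{-1}$ has the tensor $-mI$, where $m>0$ is proportional to its volume
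\cite{AK}. Choose $m$ strictly between the two eigenvalues. By
\eqref{eq:scat}, the field which one body induces on the other tends to zero
as they are moved apart, so the tensor $M_0$ of the pair tends to the sum of
the two tensors. We fix a distance for which $M_0$ is invertible and
indefinite.

The angle between a unit vector $e'$ and $M_0e'$ is continuous in $e'$ and
takes the values $0$ and $\pi$. Hence it equals the angle between $e$ and $p$
for some $e'$. It remains to rotate and dilate the pair.
\end{proof}

\subsection{Exact Realization and Area Estimate}

\begin{proposition}[{\rm Small Defects}]\label{pr:small}
For all $\kappa>1$ and $L\ge1$ there are $\delta_0,C>0$ with the following
property. Let $0<\varrho<1$, let $g$ and $\theta\le1$ be weights, and let $F$
be a smooth field with compact support. Suppose that $u$ is smooth on
$O=N(\spt F,\varrho)$ and that there
\[
\dv(\nabla u+F)=0,\qquad g/L\le|\nabla u|\le Lg,\qquad
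|\nabla^jF|\le\delta_0\theta g\varrho^{-j}\quad(0\le j\le6).
\]
Then there are a three-phase conductivity $\gamma$ and $w\in H^1$, with
$\gamma=1$ and $w=0$ outside $N(\spt F,\varrho/2)$, such that
\[
\dv\bigl(\gamma\nabla(u+w)\bigr)=0\ \text{ in }O,\qquad
\area(\gamma)\le C\varrho^{-1}\int_O\theta^{2/3}.
\]
\end{proposition}
\begin{proof}
Let $\delta_{q+1}=\delta_q^{5/4}$ and $\ell_0=\varrho$. Starting from
$(1,u,F)$ we construct $\gamma_q,u_q,F_q$ and lengths $\ell_q$ with
\[
\dv(\gamma_q\nabla u_q+F_q)=0,\qquad
|\nabla^jF_q|\le\delta_q\theta g\ell_q^{-j}\quad(0\le j\le6),
\]
such that on $N(\spt F_q,\ell_q)$ the function $u_q$ is smooth, $\gamma_q=1$
and $g/(2L)\le|\nabla u_q|\le2Lg$. We describe one step and drop the index
$q$.
\begin{remunerate}
\item \emph{Point dipoles.} Let $\sigma=\ell/10$. Choose
$s\in[\frac12\ell\delta^{1/16},\ell\delta^{1/16}]$ with $2\pi/s\in\Z$. Let
$X_i$ be the points of $s\Z^3$ at which $F\ne0$, let $p_i=s^3F(X_i)$, and let
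$P$ be the vector measure with masses $p_i$ at $X_i$. Put
\[
\tilde u=u+\dv K_\sigma*(P-F),\qquad R=\eta_\sigma*(P-F).
\]
Then $\Delta\tilde u=-\dv P+\dv R$. The field $R$ is the error of a Riemann
sum. Poisson summation and the bounds on six derivatives of $F$ give, for
every $j$,
\[
|\nabla^jR|\le C_j\delta\theta g(s/\ell)^6\ell^{-j}
\le C_j\delta^{4/3}\theta gs^{-j}.
\]
We have $|\nabla^2K_\sigma(X)|\le C|X|^{-3}$ and
$\|\nabla K_\sigma\|_{L^1}\le C\sigma$. Therefore
\begin{equation}\label{eq:log}
|\nabla(\tilde u-u)|\le C\delta\log(1/\delta)\,g
\end{equation}
at distance at least $s/20$ from the points $X_i$. The same bound holds on
$B_i=B(X_i,s/3)$ if the dipole $d_i=p_i\cdot\nabla\Gamma(\cdot-X_i)$ is
subtracted from $\tilde u$.

\item \emph{Inclusions.} Cutting off $R$ at scale $s$ and taking a Newtonian
potential, we find $z_i$ with $\Delta z_i=\dv R$ in $B_i$ and
$|\nabla^jz_i|\le C_j\delta^{4/3}\theta gs^{1-j}$. The function
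$H_i=\tilde u-d_i-z_i$ is harmonic in $B_i$, and $|\nabla H_i|$ is comparable
to $g$. In particular $|\nabla^2H_i|\le Cg/s$ on $B(X_i,s/4)$.

At $X_i$ we insert the inclusions of Lemma~\ref{le:dip} for
$e=\nabla H_i(X_i)$ and $p=p_i$. They lie in a ball of radius
$r_i\le C(\delta\theta)^{1/3}s\le s/100$. This defines $\gamma_{q+1}$. Let
$v_i$ be the field which these inclusions scatter from $H_i$. By
\eqref{eq:scat} its source has $L^1$ norm $O(gr_i^3)$ and integral
$p_i+O(gr_i^4/s)$. Expanding $\Gamma$, we see that $y_i=v_i-d_i-z_i$ satisfies
\[
|\nabla^jy_i|\le C_j\delta^{4/3}\theta gs^{1-j}\qquad
\text{for } s/20\le|X-X_i|\le s/3 .
\]

\item \emph{The new defect.} Let $\chi_i$ be a cutoff at scale $s$ which equals
$1$ on $B(X_i,s/5)$ and is supported in $B(X_i,s/4)$. Put
$u_{q+1}=\tilde u+\sum_i\chi_iy_i$. On $B(X_i,s/5)$ this is the exact solution
$H_i+v_i$. On the shell $s/10<|X-X_i|<s/3$ the field $\nabla y_i+R$ is
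divergence free and has zero flux, so $\nabla\chi_i\cdot(\nabla y_i+R)$ has
integral zero.

We use Bogovski\u{\i}'s operator \cite{Bog}: on a shell the divergence has a
right inverse on functions of mean zero, which preserves $C_c^\infty$ and is
bounded from $W_0^{j,p}$ to $W_0^{j+1,p}$, $1<p<\infty$. It yields $b_i$,
supported in the shell, with $\dv b_i=\nabla\chi_i\cdot(\nabla y_i+R)$. Set
\[
F_{q+1}=-\Bigl(1-\sum_i\chi_i\Bigr)R-\sum_i(y_i\nabla\chi_i+b_i),\qquad
\ell_{q+1}=s/20 .
\]
Then $\dv(\gamma_{q+1}\nabla u_{q+1}+F_{q+1})=0$. By scaling, for $j\le6$ and
small $\delta_0$,
\[
|\nabla^jF_{q+1}|\le C\delta^{4/3}\theta gs^{-j}
\le\delta_{q+1}\theta g\ell_{q+1}^{-j}.
\]
The set $N(\spt F_{q+1},\ell_{q+1})$ lies in $N(\spt F_q,\ell_q)$ and avoids
the balls $B(X_i,s/20)$. On it $\gamma_{q+1}=1$, and the gradient has changed
by at most the right hand side of \eqref{eq:log}. The sum of these changes
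over $q$ is less than $g/(2L)$ if $\delta_0$ is small. This closes the
induction.

\item \emph{The limit.} Step $q$ takes place within distance $\ell_q/5$ of
$\spt F_q$, and $\sum\ell_q/5<\varrho/2$. By \eqref{eq:scat} and
\eqref{eq:log},
$\|\nabla(u_{q+1}-u_q)\|_{L^2}^2\le C\delta_q\int_Og^2$. Thus $u_q-u_0$
converges in $H^1$, $\gamma_q$ converges pointwise, and $F_q\to0$. The limit
solves the equation.

For small $\delta_0$ we have
$\ell_{q+1}/\ell_q\ge\delta_q^{1/12}=(\delta_{q+1}/\delta_q)^{1/3}$, whence
$\ell_{q+1}\ge\varrho\,\delta_q^{5/12}$. The area added in step $q$ is at most
\[
C\sum_ir_i^2\le C\delta_q^{2/3}\ell_{q+1}^{-1}\int_O\theta^{2/3}
\le C\varrho^{-1}\delta_q^{1/4}\int_O\theta^{2/3},
\]
and this is summable in $q$.
\end{remunerate}
\end{proof}

\begin{theorem}[{\rm Realization}]\label{th:real}
For every sequence $\mathbf c$ there are $\kappa$ and $C$ such that, for each
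admissible pair $(u,J)$ with constants $\mathbf c$, there are a three-phase
conductivity $\gamma$ of contrast $\kappa$ and
$\hat u\in H^1_{\rm loc}(\Cy_S)$ with
\[
\dv(\gamma\nabla\hat u)=0,\qquad
\gamma=1\text{ and }\hat u=u\text{ outside }\Nb,\qquad
\area(\gamma)\le C\int_\Nb\theta^{2/3}.
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{le:grid} we may assume that $F$ vanishes to infinite order on
the grid. Let $L=4c_0^2$ and $\kappa=5L^3$, and take $\delta_0$ from
Proposition~\ref{pr:small}. The small numbers $\delta'$ and
$\varrho$, with $2\pi/\varrho\in\Z$, are fixed below in this order. We write
$O(\varrho^\infty)$ for a quantity which is bounded by $C_m\varrho^mg$ for
every $m$. A closed cube $Q$ of the grid is called \emph{bad} if it meets
$\spt F$ and $\max_Q\theta>\delta'$.
\begin{remunerate}
\item \emph{Laminates.} Divide each bad cube $Q$ into small cubes of side
$a\le\varrho$. Select those which meet $\spt F$ and have distance at least
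$10\varrho$ from $\partial Q$. In each of them apply Lemma~\ref{le:lam} to the
values of $\nabla u/g$ and $J/g$ at the center. Multiply the fields by this
value of $g$ and rescale to the period $\lambda$, so that $w,\Psi=O(\lambda g)$.
With a cutoff $\zeta$ of the small cube, add $\zeta w$ to $u$ and
$\curl(\zeta\Psi)$ to $J$.

Call the result $(u_1,J_1)$. Let $\gamma_1$ be the laminate in the selected
cubes and $1$ elsewhere, and let $F_1=J_1-\gamma_1\nabla u_1$. In a selected
cube, $F_1=O(ag)$ where $\zeta=1$, and $F_1=O(g+\lambda g|\nabla\zeta|)$
elsewhere. In the rest of $Q$ we have $F_1=F=O(\varrho^\infty)$, because there
$\spt F$ is within $12\varrho$ of the grid. Choosing $a$, $\zeta$ and $\lambda$
in this order, depending only on $\varrho$ and $\mathbf c$, we obtain
$\|F_1\|_{L^2(Q)}=O(\varrho^\infty)$.

\item \emph{Moving the defect away from the laminates.} Divide $Q$ into closed
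cubes of side $\varrho$, and let $V$ be the interior of the union of those
within distance $20\varrho$ of $\spt F$. Let $z\in H^1(V)$ have mean zero on
each component and satisfy
\[
\int_V(\gamma_1\nabla z-F_1)\cdot\nabla\varphi=0\qquad
\text{for all }\varphi\in H^1(V).
\]
A component is a union of at most $(2\pi/\varrho)^3$ cubes joined along faces,
so its Poincar\'e constant is bounded by a fixed power of $1/\varrho$. Hence
$\|z\|_{H^1(V)}=O(\varrho^\infty)$.

Let $\chi$ have compact support in $V$, with $|\nabla\chi|\le1/\varrho$ and
$\chi=1$ at distance at least $2\varrho$ from $\partial V$. We add $\chi z$ to
$u_1$, and we add the divergence free field
$\chi_V(\gamma_1\nabla z-F_1)$ to $J_1$. The defect in $Q$ becomes
$\chi_V\nabla((1-\chi)z)$. Doing this in all bad cubes gives $u_2$ with
\[
\dv(\gamma_1\nabla u_2+F^\flat+F_2)=0 .
\]
Here $F^\flat$ is the restriction of $F$ to the cubes which are not bad, and
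is smooth. The field $F_2$ is supported in the bad cubes and has $L^2$ norm
$O(\varrho^\infty)$ in each. Both are supported at distance at least
$8\varrho$ from all laminates.

\item \emph{Removing the defect.} Put $u_3=u_2-\dv K_\varrho*F_2$ and
$F_3=F^\flat+\eta_\varrho*F_2$. Then $\dv(\gamma_1\nabla u_3+F_3)=0$. For
small $\varrho$ the set $N(\spt F_3,2\varrho)$ lies in $\Nb$, and it contains
no laminate. On this set $\nabla(u_3-u)$ is locally $O(\varrho^\infty)$ in
$L^2$, and $\Delta(u_3-u)=\dv(F-F_3)$ is uniformly $O(\varrho^\infty)$.
Interior estimates give $g/L\le|\nabla u_3|\le Lg$ on $N(\spt F_3,\varrho)$.

The weight $\theta'=\min(1,\theta/\delta')$ is bounded from below by an
absolute constant near bad cubes. Thus
$|\nabla^jF_3|\le C(\delta'+\varrho)\theta'g$ for $j\le6$. We fix $\delta'$
and $\varrho$ so that $C(\delta'+\varrho)\le\delta_0$, and apply
Proposition~\ref{pr:small}. This gives $\gamma$ and $\hat u$.

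The new inclusions have area at most $C\int_\Nb\theta^{2/3}$. The laminates in
one bad cube have bounded area, and the number of bad cubes is also at most
$C\int_\Nb\theta^{2/3}$.
\end{remunerate}
\end{proof}

\section{Frequency Doubling by Twisted Wires}\label{sec:pair}

In this section $S$ is large and
\[
\Lambda=S^{3/2},\qquad g(t)=e^{-t^2/(2\Lambda)},\qquad
\omega(t)=2(\cos6t,\sin6t).
\]
The wires are the helices $Y_\pm(t)=(t,\pm\omega(t))$, which have constant
speed $|Y'|$. The defect will be supported in $\Lambda/4<t<9\Lambda/2$. On
$[0,5\Lambda]$ the function $g$ is the restriction of a weight, which we use
in Definition~\ref{def:adm}.

Choose $t_1\in\Lambda/2+[0,2]$ with $\omega_1(t_1)=\pi/2$ and
$t_2\in4\Lambda+[0,2]$ with $\omega_1(t_2)=\pi/4$. The two plane waves are
\[
u_i=A_i(t)\sin(ix_1),\qquad A_i(t)=g(t_i)e^{-i(t-t_i)}\qquad(i=1,2).
\]
(The imaginary unit is written $\mathrm i$.) Note that
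\begin{equation}\label{eq:amp}
\log\frac{g}{A_1}=(t-t_1)\Bigl(1-\frac{t+t_1}{2\Lambda}\Bigr),\qquad
\log\frac{g}{A_2}=(t_2-t)\Bigl(\frac{t+t_2}{2\Lambda}-2\Bigr).
\end{equation}
In particular $A_1+A_2\le Ce^{-\Lambda/8}g$ for $|t-\Lambda|\le2$.

Near $Y_+$ let $\rho$ be the distance from the helix, $Y_+(t^*)$ the nearest
point, $\tau$ the unit tangent there, and $n=\nabla\rho$. The point $Y_+(t_i)$
lies on a crest of $u_i$, where $\nabla u_i=(-ig,0,0)$. We fix an absolute
constant $d>0$, small compared with the radius of curvature and the distance
of the helices, such that
\begin{equation}\label{eq:crest}
\tau\cdot\nabla u_i\le-cg\qquad\text{for }\rho\le10d,\ |t-t_i|\le10d .
\end{equation}
Let $\chi(t)$ be a cutoff with values in $[0,1]$ and uniformly bounded
derivatives, which equals $1$ on $[t_1-3d,t_2+3d]$ and is supported in
$(t_1-4d,t_2+4d)$. Suppose that $\dv(\nabla V+W)=0$ and that
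$\partial_tV+W_t$ has mean zero in $x$. Then
\begin{equation}\label{eq:cut}
\begin{gathered}
\dv\bigl(\nabla(\chi V)+\chi W+T[V,W]\bigr)=0,\\
T[V,W]:=-\chi'\,\bigl(V,\ \nabla_x\Delta_x^{-1}(\partial_tV+W_t)\bigr).
\end{gathered}
\end{equation}

A current $I(t)$ in the wires is the vector measure $\mathbf W[I]$ given by
\[
\langle\mathbf W[I],\varphi\rangle
=-\sum_\pm\pm\int I\,\varphi(Y_\pm)\cdot Y_\pm'\,dt .
\]
Its divergence is the measure $\mp I'\,dt$ on $Y_\pm$. We write
$\hat f(t,\xi)=\int fe^{-\mathrm i\xi\cdot x}dx$ for $\xi\in S^{-1}\Z^2$. The
equation $-\Delta V=f$, for $f$ with mean zero in $x$, is always solved by
\begin{equation}\label{eq:green}
\hat V(\cdot,\xi)=\frac{e^{-|\xi||\cdot|}}{2|\xi|}*\hat f(\cdot,\xi)\quad
(\xi\ne0),\qquad \hat V(\cdot,0)=0 .
\end{equation}

The first lemma shows that the field of the twisted wires follows the envelope
$g$.

\begin{lemma}\label{le:far}
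Let $W=\eta_d*\mathbf W[g]$ and $-\Delta V=\dv W$. For $0\le t\le5\Lambda-1$,
the $j$th derivatives of $V$, $W$ and $T[V,W]$ are bounded by $C_jg(t)$, both
uniformly and in $L^2(dx)$.
\end{lemma}
\begin{proof}
Let $a(t)=\sin(\xi\cdot\omega(t))$ and
$I_\pm(t)=\int_0^\infty e^{-|\xi|s}(g'a)(t\pm s)\,ds$. With convolutions in
$t$,
\[
\hat V=\frac{\mathrm i}{|\xi|}\,\hat\eta_d*(I_++I_-),\qquad
\partial_t\hat V=\mathrm i\,\hat\eta_d*(I_+-I_-),\qquad
\hat W_t=2\mathrm i\,\hat\eta_d*(ga).
\]
The kernel $\hat\eta_d$ and its derivatives decay rapidly in $\xi$. Moreover
$|a|\le2|\xi|$ and $S^{-2}\sum_\xi(1+|\xi|)^{-3}\le C$. The bounds for $W$ are
immediate, and the others follow once we show that
\[
|I_\pm(t)|\le C|\xi|\,g(t)\qquad\text{for }|t|\le5\Lambda .
\]
For $|\xi|\ge6$ this follows from $|g'(t\pm s)|\le(5+s)e^{5s}g(t)$.

Let $|\xi|\le6$. Since $a(t+\pi/6)=-a(t)$, we have
$a=\sum_{m\ne0}\alpha_me^{6\mathrm imt}$ with $\sum|\alpha_m|\le C|\xi|$. For
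$m>0$ we replace the half line of integration by the segment from $t$ to
$t+6\mathrm i\Lambda$, followed by a horizontal half line. The factor
$e^{-|\xi|s}$ has modulus at most $1$ on this path. At the point
$t+\mathrm iy$ of the segment the integrand is at most
\[
11\,g(t)\,e^{y^2/(2\Lambda)-6y}\le11\,g(t)\,e^{-3y}.
\]
The half line contributes at most
$C\Lambda^{1/2}e^{18\Lambda-36\Lambda}\le Cg(t)$. For $m<0$ we use the lower
half plane.
\end{proof}

The radius $r\ll d$ of the wires will be fixed later. Put
\[
v=(K_d-K_r)*\dv\mathbf W[\chi g],\qquad
-\Delta v=\dv\bigl((\eta_r-\eta_d)*\mathbf W[\chi g]\bigr).
\]
This function is smooth and is supported within distance $d$ of the helices.

\begin{lemma}\label{le:near}
Let $\sigma=-(\chi g)'/|Y'|$, and let $2\pi\rho\,m_r(\rho)$ be the integral of
$\eta_r$ over a cylinder of radius $\rho$ whose axis contains the origin. For
$\rho\le d$, with a constant independent of $r$,
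\[
\nabla v=-\sigma(t^*)\,m_r(\rho)\,n+O\bigl(g\log(1/r)\bigr).
\]
\end{lemma}
\begin{proof}
The kernel $K=K_d-K_r$ satisfies $|\nabla^jK(X)|\le C(|X|+r)^{-1-j}$. Let $s$
be the arc length from the nearest point; only $|s|\le3d$ contributes. We
replace the helix by its tangent and the density $\sigma$ by $\sigma(t^*)$.
This changes $\nabla v$ by at most
\[
Cg\int_{-3d}^{3d}\Bigl(\frac{|s|}{(|s|+r)^2}+\frac{s^2}{(|s|+r)^3}\Bigr)ds
\le Cg\log(1/r).
\]
By Gauss' theorem the straight line produces the gradient
$-\sigma(t^*)(m_r-m_d)n$, and $m_d$ is bounded.
\end{proof}

Next we exchange the two plane waves by a source inside one wire.

\begin{lemma}\label{le:exch}
There is a smooth field $F_a$, supported in the closed ball of radius $r$ about
$Y_+(\Lambda)$, such that the solution of $-\Delta Z=\dv F_a$ satisfies
\[
u_1+Z=u_2+Z^\sharp\qquad\text{for }t\ge\Lambda+1 .
\]
The $j$th derivatives of $F_a$, of $Z$ for $0\le t\le\Lambda+2$, and of
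$Z^\sharp$ for $\Lambda+1\le t\le5\Lambda$ are bounded by
$C_{j,r}e^{-\Lambda/10}g$.
\end{lemma}
\begin{proof}
Let $\beta=\eta_r(\cdot-Y_+(\Lambda))$. For a polynomial $Q(\xi)$ let $F_a$
point in the direction $x_1$, with component
$-\mathrm iQ(-\mathrm i\nabla_x)\beta$. Then $\dv F_a$ has mean zero in $x$. By
\eqref{eq:green} and the mean value property,
\[
\hat Z(t,\xi)=\frac{\xi_1Q(\xi)}{2|\xi|}\,
e^{-|\xi|(t-\Lambda)-\mathrm i\xi\cdot\omega(\Lambda)}\qquad(t\ge\Lambda+1).
\]
We prescribe $Q$ at the frequencies with $|\xi_1|,|\xi_2|\le3$ so that
$\hat Z=\hat u_2-\hat u_1$ there. Only the values at $(\pm1,0)$ and $(\pm2,0)$
are nonzero, and they are $O(S^2e^{-\Lambda/8}g(\Lambda))$.

Each Lagrange polynomial of this set of frequencies is a product of $12S$
factors $(S\xi_l-m)/(m'-m)$ with distinct integers $|m|,|m'|\le3S$. The bounds
on the derivatives of $\eta$ therefore give
\[
|\nabla^jF_a|\le\exp\bigl(C_{j,r}S\log S-\Lambda/8\bigr)\,g(\Lambda).
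\]
By \eqref{eq:green} the derivatives of $Z$ obey a bound of the same form. The
remainder $Z^\sharp$ contains only frequencies $|\xi|>3$, which gives the
additional factor $e^{-3(t-\Lambda)}$. Now $S\log S=o(\Lambda)$, and
$g(\Lambda)e^{-3(t-\Lambda)}\le g(t)$ on $[\Lambda,5\Lambda]$. Finally we take
real parts.
\end{proof}

\begin{theorem}[{\rm Frequency Doubling}]\label{th:pair}
There is a sequence $\mathbf c$ such that for all large $S$ there is an
admissible pair $(u,J)$ with constants $\mathbf c$ and the following
properties:
\begin{remunerate}
\item $u=u_1$ for $t\le t_1-1$, $u=u_2$ for $t\ge t_2+1$, and $\Nb$ lies
      between these two planes;
\item $\int_\Nb\theta^{2/3}\le CS^{11/6}$.
\end{remunerate}
\end{theorem}
\begin{proof}
Let $\ve=r^{1/2}$. Until the last step, $c$ and $C$ are independent of $r$,
and $o(1)$ is a quantity which becomes arbitrarily small if first $r$ is small
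and then $S$ is large.
\begin{remunerate}
\item \emph{The background.} Put
\[
(B,F_c)=\begin{cases}
\bigl(u_1+\chi Z,\ F_a+T[Z,0]\bigr)&\text{for }t\le2\Lambda,\\
\bigl(u_2+\chi Z^\sharp,\ T[Z^\sharp,0]\bigr)&\text{for }t\ge2\Lambda.
\end{cases}
\]
By \eqref{eq:cut}, $\dv(\nabla B+F_c)=0$. Let $B_0=\zeta u_1+(1-\zeta)u_2$,
where $\zeta(t)$ decreases from $1$ to $0$ on $[\Lambda+1,\Lambda+2]$. The
operator $\nabla_x\Delta_x^{-1}$ costs only a power of $S$. Hence, by
Lemma~\ref{le:exch}, $B-B_0$ and $F_c$ are $o(1)g$ together with each
derivative. By \eqref{eq:amp}, $|B_0|\le g$ for $t_1\le t\le t_2$, and
$|\nabla^jB_0|\le C_jg$ for $t_1-1\le t\le t_2+1$.

\item \emph{The potential of the wires.} Let $b(t)=B_0(Y_+(t))$. Then
$b(t_i)=g(t_i)$, and $b'\le-cg$ for $|t-t_i|\le10d$ by \eqref{eq:crest}. Take a
cutoff $\chi_1\in C_c^\infty(t_1,t_2)$ with values in $[0,1]$ and
$\chi_1=1$ on $[t_1+d,t_2-d]$. Near each $t_i$ we choose a fixed profile for
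which $|t-t_i||\chi_1'|$ is small. Put $h=\chi_1(g-b)\ge0$. Since
$|g-b|\le C|t-t_i|g$ near $t_i$, and $g'\le-g/2$ on $[t_1,t_2]$,
\begin{equation}\label{eq:down}
(b+h)'=(1-\chi_1)b'+\chi_1g'+\chi_1'(g-b)\le-cg\qquad\text{on }[t_1,t_2].
\end{equation}
Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $[0,2]$ and $\psi=0$
on $[3,\infty)$. Put $H=h(t^*)\psi(\rho/r)$ near $Y_+$, extend it as an odd
function of $x$ to a neighborhood of $Y_-$, and by zero elsewhere.

\item \emph{The pair.} Define
\[
\begin{gathered}
F_w=\eta_r*\mathbf W[\chi g],\qquad
F_b=\chi W-\eta_d*\mathbf W[\chi g]+T[V,W],\\
U=B+\ve(v+\chi V),\qquad u=U+H,\qquad J=\nabla U+\ve F_w+\ve F_b+F_c .
\end{gathered}
\]
By \eqref{eq:cut}, $\dv J=0$. The field $F_b$ is supported in the two slabs
\[
t_1-5d\le t\le t_1-2d,\qquad t_2+2d\le t\le t_2+5d .
\]
The defect $F=\ve F_w+\ve F_b+F_c-\nabla H$ is supported in these slabs and in
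the tubes of radius $3r$ about the arcs $Y_\pm([t_1-5d,t_2+5d])$.

We claim that $J\cdot\nabla u\ge cg^2$ on $N(\spt F,r)$. Apart from the
negligible terms $B-B_0$ and $F_c$, the construction is odd under $x\mapsto-x$.
So it suffices to treat one of the helices. By Lemmas~\ref{le:far} and
\ref{le:near},
\begin{equation}\label{eq:gradU}
\nabla U=\nabla B_0-\ve\sigma(t^*)m_r(\rho)\,n+o(1)g\qquad(\rho\le d),
\end{equation}
and $\nabla U=\nabla B_0+o(1)g$ at distance at least $d$ from both helices.
Since $m_r\le C/r$, we have $r|\nabla U|=o(1)g$. Since $\chi g\ge0$,
\begin{equation}\label{eq:Fw}
\ve F_w=-f\,(\tau+O(r)),\qquad f\ge0,
\end{equation}
where $f$ is supported in $\rho\le r$. If $\rho\le r/2$ and
$t^*\in[t_1,t_2]$, then $f\ge c\ve r^{-2}g$.

\item \emph{The ends.} Consider a point of $N(\spt F,r)$ which lies within $r$
of a slab, or satisfies $\rho\le4r$ and $t^*\notin[t_1,t_2]$. There $u=U$. If
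$\rho\le d$, then $\tau\cdot\nabla U\le-cg$ by \eqref{eq:crest} and
\eqref{eq:gradU}. Away from the helices we use $|\nabla u_i|=iA_i\ge cg$. In
both cases $|\nabla U|\ge cg$, and $F_w\cdot\nabla U\ge0$ by \eqref{eq:Fw}.
Hence
\[
J\cdot\nabla u\ge|\nabla U|^2-o(1)g|\nabla U|\ge cg^2 .
\]

\item \emph{The wire.} Let $\rho\le4r$ and $t^*\in[t_1,t_2]$. Then $F_b=0$,
$\sigma(t^*)\ge cg$, and
\[
\nabla u=\nabla U+\psi\,\nabla(h(t^*))+r^{-1}h\psi'\,n .
\]
For $\rho\ge r/2$, \eqref{eq:gradU} gives $n\cdot\nabla U\le-cr^{-1/2}g$. Thus
the last term has a nonnegative product with $\nabla U$. The middle term is
$O(g)$. On the support of $F_w$ we have $\psi=1$, and by \eqref{eq:down}
\[
\tau\cdot\nabla u=(b+h)'(t^*)/|Y'|+o(1)g\le-cg .
\]
With \eqref{eq:Fw} we obtain, for large $S$,
\[
J\cdot\nabla u\ge\tfrac12|\nabla U|^2+cfg-Cg^2 .
\]
The first term is at least $cr^{-1}g^2$ if $\rho\ge r/2$. The second is at
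least $cr^{-3/2}g^2$ if $\rho\le r/2$. This proves the claim for small $r$.

\item \emph{The weight $\theta$.} We now fix $r$. Then the derivatives of
$\nabla u$ and $F$ are bounded by $C_jg$ on $N(\spt F,r)$. The tubes have
volume $O(\Lambda)$, so Lemmas~\ref{le:far} and \ref{le:exch} give
$\int|\nabla^jF|^2g^{-2}\le C_j\Lambda$. Let
\[
\theta_j(X)=\sup_{X'}e^{-{\rm dist}(X,X')}\,|\nabla^jF(X')|/g(X').
\]
These are bounded weights, and $\int\theta_j^2\le C_j\Lambda$ by the Sobolev
inequality on the cubes of the grid. For suitable $\epsilon_j>0$, independent
of $S$, the weight $\theta=\sum\epsilon_j\theta_j$ satisfies $\theta\le1$ and
$\int\theta^2\le\Lambda$. The pair is admissible, with $c_0\ge1/r$. Since
$|\Nb|\le CS^2$, H\"older's inequality gives
\[
\int_\Nb\theta^{2/3}\le CS^{4/3}\Lambda^{1/3}=CS^{11/6}.
\]
\end{remunerate}
\end{proof}

\section{Iterated Doubling and the Failure of Unique Continuation}
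\label{sec:iter}

The interface area $S^{11/6}$ of one doubling is small compared with the cross
section $S^2$. This allows us to use infinitely many of them.

\begin{theorem}[{\rm Nonunique Continuation}]\label{th:main}
There is $\kappa>1$ with the following property. For every $\ve>0$ there are
disjoint open sets $D_\pm\subset(-\ve,0)\times(\R/2\pi\Z)^2$ with
\[
\Per(D_+)+\Per(D_-)<\ve,
\]
a positive integer $k$, and a weak solution $u\in H^1_{\rm loc}(\Cy_1)$ of
\eqref{eq:cond} for the conductivity \eqref{eq:three}, such that
\[
u=e^{-kt}\sin kx_1\quad\text{for }t<-\ve,\qquad u=0\quad\text{for }t>0 .
\]
Consequently, unique continuation fails in $\R^n$, $n\ge3$, for a scalar
conductivity in $BV_{\rm loc}$ with values in $\{\kappa^{-1},1,\kappa\}$.
\end{theorem}
\begin{proof}
\begin{remunerate}
\item By Theorems~\ref{th:real} and \ref{th:pair}, for each large $S$ we have
a three-phase conductivity $\gamma_S$ on $\Cy_S$, of fixed contrast $\kappa$,
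with $\area(\gamma_S)\le CS^{11/6}$. We also have a solution $u_S$ which equals
$u_1$ near $t=0$ and $u_2$ near $t=5\Lambda$, and $\gamma_S=1$ near these
planes. The amplitudes satisfy $A_2(5\Lambda)\le e^{-\Lambda}A_1(0)$.

\item For $j\ge j_0$ put
\[
k_j=2^j,\qquad S_j=2^{\lfloor j/2\rfloor},\qquad\Lambda_j=S_j^{3/2},\qquad
T_j=-\sum_{l\ge j}5\Lambda_l/k_l .
\]
The series converges because $\Lambda_l/k_l\le2^{-l/4}$. For
$T_j\le t\le T_{j+1}$ let
\[
\gamma(t,x)=\gamma_{S_j}\bigl(k_j(t-T_j),k_jx\bigr),\qquad
u(t,x)=\mu_j\,u_{S_j}\bigl(k_j(t-T_j),k_jx\bigr).
\]
These functions are $2\pi$-periodic in $x$, since $S_j$ divides $k_j$. We
choose $\mu_j>0$ successively so that
$u=a_je^{-k_j(t-T_j)}\sin k_jx_1$ on both sides of $t=T_j$. Then
$a_{j+1}\le e^{-\Lambda_j}a_j$. For $t<T_{j_0}$ we continue the first plane
wave, and for $t>0$ we put $u=0$. In both regions $\gamma=1$.

\item The $j$th layer consists of $(k_j/S_j)^2$ period cells, each with
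interface area at most $Ck_j^{-2}S_j^{11/6}$. Hence
\[
\area(\gamma)\le C\sum_{j\ge j_0}S_j^{-1/6}.
\]
For large $j_0$ both this sum and $|T_{j_0}|$ are less than $\ve$.

\item By Green's formula the energy $\int\gamma|\nabla u|^2$ of the $j$th
layer is $2\pi^2(k_ja_j^2-k_{j+1}a_{j+1}^2)$. The sum over $j$ is finite. The
traces of $u$ and $\gamma\partial_tu$ on $t=T_j$ are bounded by $k_ja_j$,
which tends to zero. Thus $u\in H^1_{\rm loc}(\Cy_1)$. Testing the equation on
$\{t<T_j\}$ and letting $j\to\infty$ shows that it holds across $t=0$.
\end{remunerate}
We take $k=k_{j_0}$ and normalize $u$. The last assertion follows by extending
periodically and adding variables on which $\gamma$ and $u$ do not depend.
\end{proof}

\section{Consequences for Approximation and Control}\label{sec:cons}

Let $\gamma$, $u$ and $k$ be as in Theorem~\ref{th:main} with $\ve<1/2$, and
let $\Omega=(-1,1)\times(\R/2\pi\Z)^2$.

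\begin{corollary}
\begin{remunerate}
\item The local solution $e^{kt}\sin kx_1$ on $\{-1<t<-1/2\}$ is not an $L^2$
      limit of solutions of \eqref{eq:cond} in $\Omega$.
\item The heat equation, with time variable $s$,
\[
\partial_sy-\dv(\gamma\nabla y)=f\ \text{ in }\Omega,\qquad
y|_{t=1}=0,\qquad(\partial_\nu y-ky)|_{t=-1}=0,
\]
      is neither null controllable nor approximately controllable, in any
      time, by controls $f$ supported in $\{t>0\}$.
\end{remunerate}
\end{corollary}
\begin{proof}
If $v$ solves \eqref{eq:cond} in $\Omega$, Green's formula with $u$ gives
\[
\int(\partial_tv+kv)\sin kx_1\,dx=0\qquad\text{for }-1<t<-1/2 .
\]
This identity passes to $L^2$ limits of harmonic functions, and
$e^{kt}\sin kx_1$ violates it.

The function $u$ satisfies both boundary conditions and vanishes on the
support of $f$. Hence $\int_\Omega yu$ is constant in time for every control.
\end{proof}

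\begin{remark}\rm
The proof uses a large contrast, and it uses phases on both sides of the
background value $1$ (Lemma~\ref{le:dip}). It bounds the perimeters of
$D_\pm$, not the measure of their topological boundaries. We do not decide
whether there is an example with two phases, with small contrast, or with
$\mathcal H^2(\partial D_\pm)<\infty$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ale} G.~Alessandrini, \emph{Strong unique continuation for general
elliptic equations in 2D}, arXiv:1004.4527.
\bibitem{AK} H.~Ammari and H.~Kang, \emph{Polarization and Moment Tensors},
Springer, 2007.
\bibitem{AKS} N.~Aronszajn, A.~Krzywicki, and J.~Szarski, \emph{A unique
continuation theorem for exterior differential forms on Riemannian manifolds},
Ark. Mat., 4 (1962).
\bibitem{BDL} A.~Benabdallah, Y.~Dermenjian, and J.~Le~Rousseau, \emph{On the
controllability of linear parabolic equations with an arbitrary control
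location for stratified media}, C. R. Math. Acad. Sci. Paris, 344 (2007).
\bibitem{Bog} M.~E. Bogovski\u{\i}, \emph{Solution of the first boundary value
problem for an equation of continuity of an incompressible medium}, Soviet
Math. Dokl., 20 (1979); see also G.~P. Galdi, \emph{An Introduction to the
Mathematical Theory of the Navier--Stokes Equations}, Springer, 2011,
Section III.3.
\bibitem{CS} M.~Camar-Eddine and P.~Seppecher, \emph{Closure of the set of
diffusion functionals with respect to the Mosco-convergence}, Math. Models
Methods Appl. Sci., 12 (2002).
\bibitem{DFLVW} M.~Di~Cristo, E.~Francini, C.-L. Lin, S.~Vessella, and J.-N.
Wang, \emph{Carleman estimate for second order elliptic equations with
Lipschitz leading coefficients and jumps at an interface}, J. Math. Pures
Appl., 108 (2017).
\bibitem{DOP} A.~Doubova, A.~Osses, and J.-P. Puel, \emph{Exact controllability
to trajectories for semilinear heat equations with discontinuous diffusion
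coefficients}, ESAIM Control Optim. Calc. Var., 8 (2002).
\bibitem{FZ} E.~Fern\'andez-Cara and E.~Zuazua, \emph{On the null
controllability of the one-dimensional heat equation with BV coefficients},
Comput. Appl. Math., 21 (2002).
\bibitem{Fil} N.~Filonov, \emph{Second-order elliptic equation of divergence
form having a compactly supported solution}, J. Math. Sci., 106 (2001).
\bibitem{Jez} C.~Jeznach, \emph{Elliptic unique continuation below the
Lipschitz threshold}, arXiv:2507.23614.
\bibitem{LL} J.~Le~Rousseau and N.~Lerner, \emph{Carleman estimates for
anisotropic elliptic operators with jumps at an interface}, Anal. PDE, 6
(2013).
\bibitem{Liu} M.~Liu, \emph{Boundary measurements and unique continuation for
scalar H\"older conductivities}, arXiv:2612.10207.
\bibitem{Man} N.~Mandache, \emph{On a counterexample concerning unique
continuation for elliptic equations in divergence form}, Math. Phys. Anal.
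Geom., 1 (1998).
\bibitem{MS} A.~Marino and S.~Spagnolo, \emph{Un tipo di approssimazione
dell'operatore $\sum D_i(a_{ij}D_j)$ con operatori $\sum D_j(\beta D_j)$}, Ann.
Scuola Norm. Sup. Pisa, 23 (1969).
\bibitem{Mil} K.~Miller, \emph{Nonunique continuation for uniformly parabolic
and elliptic equations in self-adjoint divergence form with H\"older continuous
coefficients}, Arch. Rational Mech. Anal., 54 (1974).
\bibitem{Nas} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math., 60
(1954).
\bibitem{OAI} OpenAI, \emph{Nonuniqueness for bounded measurable scalar
conductivities in three dimensions}, preprint, 2026, github.com/openai/math.
\bibitem{Pli} A.~Pli\'s, \emph{On non-uniqueness in Cauchy problem for an
elliptic second order differential equation}, Bull. Acad. Polon. Sci., 11
(1963).
\bibitem{Sharp} \emph{Sharp nonuniqueness for Calder\'on's problem below
$W^{1,2}$}, arXiv:2612.48640.
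\bibitem{Wol} T.~H. Wolff, \emph{A property of measures in $\R^N$ and an
application to unique continuation}, Geom. Funct. Anal., 2 (1992).
\end{thebibliography}

\end{document}
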